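\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Cc}{\mathcal C}
\newcommand{\hole}{\mathsf E}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ave}[1]{\left\langle#1\right\rangle}

\begin{document}

\title[Level spacings for rectangles]{On the level spacing distribution for rectangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

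\begin{abstract}
We prove that there are rectangles whose Laplace eigenvalues, with Dirichlet, Neumann or any Robin boundary condition, have Poisson statistics along a sequence of energies. In particular the level spacing distribution tends to $e^{-s}$ along that sequence, the law predicted by Berry and Tabor. These rectangles include explicit examples and are generic in the sense of Baire, and for them no limit exists along all energies. We also obtain Poisson statistics along a sequence for topologically generic flat two-dimensional tori, and for boxes in every dimension. The results come from an exact description of how the clustered spectrum of a rational rectangle turns into a Poissonian one under deformation.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The spacing problem}
Let $\mathcal R_\alpha$ be the rectangle of area $4\pi$ whose sides have ratio $\alpha$. Fix $\sigma\in[0,\infty]$, and let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of the Robin problem
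\[
\nabla^2F+\lambda F=0\ \text{ in }\mathcal R_\alpha,\qquad \frac{\partial F}{\partial n}+\sigma F=0\ \text{ on }\partial\mathcal R_\alpha .
\]
In the Neumann case $\sigma=0$ these are the numbers $\frac\pi4(\alpha m^2+\alpha^{-1}n^2)$ with integers $m,n\ge0$, and in the Dirichlet case $\sigma=\infty$ one takes $m,n\ge1$. By Weyl's law the mean spacing is one.

Berry and Tabor \cite{BT} conjectured that the levels of a generic integrable system are locally those of a Poisson process, so that the gaps $\lambda_{n+1}-\lambda_n$ have the distribution $P(s)=e^{-s}$. In a degenerate system the levels form clusters instead, and $P(s)$ is a delta function. This was shown by Rudnick and Wigman for the Robin problem on the hemisphere \cite{RW}, and it also holds for $\mathcal R_\alpha$ when $\alpha^2$ is rational \cite{CK,RWY}. They expect the exponential law to appear once the hemisphere is deformed to another spherical cap \cite{RW}, or $\alpha^2$ to a Diophantine irrational \cite{RW2}. Our goal is to prove, for rectangles, that deformation does turn the delta function into the exponential law, and to find the energy at which this happens.

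\subsection{Poisson statistics}
Throughout, $B$ is a fixed finite union of bounded intervals, of total length $|B|>0$. The hole probability is
\[
\hole(Y;B)=\frac1Y\meas\{\xi\in[0,Y]:\ \xi+B\text{ contains no }\lambda_n\}.
\]
We call the spectrum \emph{Poissonian along} $Y_j\to\infty$ if $\hole(Y_j;B)\to e^{-|B|}$ for every $B$. As we recall in \S\ref{sec:spacings}, the point process $\{\lambda_n-\xi\}$, with $\xi$ uniform in $[0,Y_j]$, then converges in distribution to the Poisson process of intensity one. Moreover, for all $k\ge1$ and $s_1,\dots,s_k\ge0$,
\begin{equation}\label{joint}
\frac1{Y_j}\#\{\lambda_n\le Y_j:\ \lambda_{n+i}-\lambda_{n+i-1}>s_i\text{ for }1\le i\le k\}\longrightarrow e^{-s_1-\dots-s_k}.
\end{equation}

\begin{thm}\label{thm:main}
Let $\alpha>0$ be irrational, and suppose that there are infinitely many fractions $a_j/b_j$ with
\begin{equation}\label{liouville}
\delta_j:=\Big|\alpha-\frac{a_j}{b_j}\Big|<\frac1{\exp\exp\exp(b_j^7)} .
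\end{equation}
Then for every $\sigma\in[0,\infty]$ the spectrum of $\mathcal R_\alpha$ is Poissonian along
\[
Y_j=\delta_j^{-1}\,(\log\delta_j^{-1})^{\log2}\exp\big((\log\log\delta_j^{-1})^{3/5}\big).
\]
\end{thm}

These $\alpha$ form a dense $G_\delta$ set. An explicit one is $\sum_j1/b_j$, where $b_1=2$ and $b_{j+1}=2^{2^{2^{2^{b_j}}}}$.

To our knowledge, the exponential law was not previously known for any Euclidean billiard or flat torus, even along a subsequence. The earlier results concern correlations of low order. Poisson pair correlation was proved by Sarnak \cite{Sarnak} for almost all flat tori, and by Eskin, Margulis and Mozes \cite{EMM} under a Diophantine condition. See \cite{Marklof} for inhomogeneous forms, \cite{RW2} for the Robin problem, and \cite{KMW} for three-dimensional boxes. Aistleitner, Blomer and Radziwi{\l}{\l} \cite{ABR} computed the triple correlation on average over flat tori. Sinai \cite{Sinai} and Major \cite{Major} obtained a Poisson law for lattice points near a random rough curve.

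The closest analogue of Theorem~\ref{thm:main} is the theorem of Rudnick, Sarnak and Zaharescu \cite{RSZ} that $\alpha n^2\bmod1$ is Poissonian along a subsequence for topologically generic $\alpha$. We share their strategy of working near rationals. Their proof counts points on curves over finite fields, and ours is of a different nature.

The numbers \eqref{liouville} have measure zero. The Berry--Tabor conjecture for Diophantine or almost all $\alpha$, where a limit along all energies is expected, is not settled here, and neither is the conjecture for spherical caps.

\subsection{From clusters to Poisson}
We deduce Theorem~\ref{thm:main} from a description of the whole transition. Let $\Phi$ be the standard normal distribution function, and for $0\le\rho\le1$ let
\[
P_\rho(s)=(1-\rho)\,\delta(s)+\rho^2e^{-\rho s} .
\]
Thus $P_0$ is the delta function at the origin, and $P_1(s)=e^{-s}$.

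\begin{thm}\label{thm:transition}
Fix $\sigma\in[0,\infty]$. Let $Y\to\infty$, let $\alpha$ vary in a compact subset of $(0,\infty)$, and let $a,b$ be positive integers with $ab\le(\log\log\log Y)^{1/3}$. Define $u\in[-\infty,\infty)$ by
\[
Y\,\Big|\alpha-\frac ab\Big|=(\log Y)^{\log2}\cdot2^{u\sqrt{\log\log Y}},
\]
and put $\rho=\Phi(u)$. Then, uniformly for $u\le(\log\log Y)^{1/6}$,
\[
\hole(Y;B)=e^{-\rho|B|}+o(1).
\]
The level spacing distribution is asymptotically $P_\rho$: for every $s>0$,
\begin{equation}\label{tail}
\frac1Y\#\{\lambda_n\le Y:\ \lambda_{n+1}-\lambda_n>s\}=\rho e^{-\rho s}+o(1).
\end{equation}
\end{thm}

There is no averaging over $\alpha$ in this statement. It shows in particular that the subsequence in Theorem~\ref{thm:main} cannot be dispensed with.

\begin{cor}\label{cor:all}
If $\alpha$ is as in Theorem~\ref{thm:main}, then every $P_\rho$, $0\le\rho\le1$, is the limiting level spacing distribution of $\mathcal R_\alpha$ along some sequence of energies.
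\end{cor}

That the spacing distribution of a topologically generic flat torus does not converge is due to Sarnak \cite{Sarnak}.

\subsection{Tori and boxes}
For a flat torus we remove the systematic double multiplicity and rescale to mean spacing one. For a rectangular box in $\R^d$ we replace each eigenvalue $\lambda$ by $c\lambda^{d/2}$, the main term of Weyl's law.

\begin{thm}\label{thm:generic}
The spectrum is Poissonian along some sequence of energies
\begin{enumerate}[(a)]
\item for a dense $G_\delta$ set of flat two-dimensional tori;
\item for a dense $G_\delta$ set of rectangular boxes in $\R^d$, for each $d\ge3$, with Dirichlet or Neumann boundary conditions.
\end{enumerate}
\end{thm}

\subsection{The method}
For rational $\alpha$, a multiple Neumann eigenvalue corresponds to the lattice points on a circle $|z|^2=N$. When $\alpha$ moves, it opens into a cluster of width $\tau\asymp Y|\alpha-a/b|$, in which the position of a level records the angle of its lattice point. The circle through a typical lattice point carries about $2^{\omega}$ points, where $\omega$ obeys the Erd\H os--Kac law. Clusters with $2^\omega$ much larger than $\tau$ produce the atom of $P_\rho$. The other clusters are sparse, and many of them overlap.

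A superposition of many sparse independent sequences is Poissonian. This is a familiar heuristic for the Berry--Tabor conjecture (see e.g.\ \cite{Makino}), and the difficulty is to prove independence. As in \cite{EH,KL}, we write the angles on a circle as signed sums of angles of Gaussian primes. Kurlberg and Lester \cite{KL} used this to show that the angles on \emph{one} typical circle have Poisson spacings. We need several circles $N,N+h_1,\dots,N+h_k$ at once, and we have no control of the joint behaviour of their large prime factors. The main observation is that a sum of random angles equidistributes with a failure probability smaller than any power of $1/\log Y$ (\S\ref{sec:sampler}). We can therefore take a union bound over all possible behaviours of the large primes (\S\ref{sec:indep}). In \S\S\ref{sec:close}--\ref{sec:density} we deduce the Poisson law and compute its intensity.

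\section{Clusters}\label{sec:clusters}

\subsection{The levels}
Let $X\to\infty$ and $L=\log\log X$. Let $\Lambda$ be a lattice with
\[
q\Z[i]\subseteq\Lambda\subseteq\Z[i],\qquad 1\le q\le(\log L)^{1/3},
\]
and let $v\le q^2$ be its index in $\Z[i]$. We consider the quadratic form
\[
Q(z)=|z|^2\big(1+\eta g(\arg z)\big),\qquad g(\theta)=\cos2(\theta-\theta_0),
\]
in one of two cases:
\begin{itemize}
\item[(R)] $\theta_0=0$, $\overline\Lambda=\Lambda$, and $\nu=4$. The points $\pm z,\pm\bar z$ are called equivalent.
\item[(T)] $\Lambda$ and $\theta_0$ are fixed, $\tan\theta_0$ is irrational, and $\nu=2$. The points $\pm z$ are called equivalent.
\end{itemize}
Put $r(N)=\nu^{-1}\#\{z\in\Lambda:|z|^2=N\}$. Its mean value is $D=\pi/(\nu v)$.

The \emph{levels} are the numbers
\begin{equation}\label{levels}
\frac{Q(z)+\beta}\Delta,\qquad z\in\Lambda,\quad 0<|z|^2\le2X,\quad\beta\in\Oc .
\end{equation}
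Here $\Delta>0$, and $\Oc\subset[0,\infty)$ is a nonempty set of offsets satisfying
\begin{equation}\label{offsets}
\#\Oc\ll\frac1{D\Delta},\qquad|\beta-\beta'|\ge\Delta\log X\quad\text{for distinct }\beta,\beta'\in\Oc .
\end{equation}
The offsets are needed only for boxes. For rectangles and tori we use the \emph{planar case} $\Oc=\{0\}$, $\Delta=1/D$. We set
\[
Y=X/\Delta,\qquad\tau=|\eta|Y=2^{L+u\sqrt L},
\]
and assume that $u\le2L^{1/6}$ and that $\Phi(u)$ tends to a limit $\rho$. If $\rho>0$ then $\tau=(\log X)^{\log2+o(1)}$. Implied constants may depend on $B$, but in case (R) they do not depend on $\Lambda$.

\subsection{Gaussian primes}
Let $y=\exp(L^3)$, and let $\Pc$ be the set of primes $p\equiv1\bmod4$ with $y<p\le X^{1/L^2}$. Let $\Pc_q$ consist of those $p\in\Pc$ which factor as $p=\varpi_p\overline{\varpi}_p$ with $\varpi_p\equiv1\bmod q$. We fix such a $\varpi_p$ and put $\theta_p=\arg\varpi_p$. Then
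\begin{equation}\label{mertens}
\sum_{p\in\Pc}\frac2p=L+O(\log L),\qquad\sum_{p\in\Pc_q}\frac2p\ge(1+o(1))\frac L{q^2}.
\end{equation}
The second estimate follows from the Siegel--Walfisz theorem for $\Q(i)$ \cite{Mitsui}: the prime ideals of norm at most $x$ are equidistributed among the ray classes modulo $q$, uniformly for $q\le\log x$. There are at most $q^2$ such classes.

By a theorem of Hecke and Kubilius \cite{Kubilius}, the number of Gaussian primes of norm at most $x$ with argument in an arc $J$ is $\frac2\pi|J|\operatorname{Li}(x)+O(xe^{-c\sqrt{\log x}})$, uniformly in $J$. We only need the consequence
\begin{equation}\label{sector}
\#\{\varpi:|\varpi|^2\le x,\ \arg\varpi\in J\}\ll\frac{|J|x}{\log x}\qquad\big(x\ge y,\ |J|\ge(\log X)^{-5}\big).
\end{equation}

\subsection{Regular and heavy circles}
Let $N\le2X$ be a positive sum of two squares. Denote by $\omega(N)$ the number of primes of $\Pc$ dividing $N$. Denote by $\Omega(N)$ the number of Gaussian prime factors, with multiplicity, of any $z$ of norm $N$. The number of Gaussian integers of norm $N$ lies between $2^{\omega(N)}$ and $4\cdot2^{\Omega(N)}$. In particular
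\begin{equation}\label{few}
\#\{N:\omega(N)\ge w\}\ll2^{-w}X .
\end{equation}
Put
\[
K=\log_2\tau-L^{1/3},\qquad\ell=\lfloor L/(2q^2)\rfloor,\qquad T=\lfloor(\log\log L)^{1/3}\rfloor ,
\]
where $\log_2$ is the logarithm to base $2$. Let $N^\flat$ be the largest divisor of $N$ composed of primes up to $X^{1/T^2}$. We call $N$ \emph{regular} if
\begin{enumerate}[(i)]
\item $X/L\le N\le2X$;
\item $\omega(N)\ge L-L^{2/3}$ and $\Omega(N)\le K$;
\item at least $\ell$ primes of $\Pc_q$ divide $N$ exactly once;
\item $N^\flat\le X^{1/T}$.
\end{enumerate}
We call $N$ \emph{heavy} if $\omega(N)\ge\log_2(1+\tau)+L^{1/3}$. Let $r^*(N)=r(N)$ for regular $N$, and $r^*(N)=0$ otherwise.

\begin{lem}\label{lem:EK}
Uniformly for $0\le x\le2X$,
\[
\sum_{N\le x}r^*(N)=\rho Dx+o(DX).
\]
The sum of $r(N)$ over those $N\le2X$ which are neither regular nor heavy is $o(DX)$.
\end{lem}

\begin{proof}
By monotonicity we may assume $x\asymp X$. Choose $z\in\Lambda$ uniformly with $0<|z|^2\le x$, and put $N=|z|^2$. Counting lattice points in a disc gives $\Prob(w\mid z)\ll v/|w|^2$ for all $w\ne0$, and
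\[
\Prob(w\mid z)=|w|^{-2}+O(vX^{-1/2})\qquad\text{if }(w,q)=1 .
\]
Hence any fixed number of the events $p\mid N$, $p\in\Pc$, behave as independent events of probability $2/p-1/p^2$, with an error $O(vX^{-1/2})$. As $\#\Pc=X^{o(1)}$, each moment of $\omega(N)$ agrees with that of the independent model up to $O(X^{-1/3})$. By \eqref{mertens}, $(\omega(N)-L)/\sqrt L$ is asymptotically standard normal; this is the usual proof of the Erd\H os--Kac theorem by moments. In the same way, Chebyshev's inequality shows that $N$ has at least $\ell$ prime factors in $\Pc_q$ with probability $1-o(1)$.

The probability that $p^2\mid N$ for some $p\in\Pc$ is $O(v/y)$. The mean of $\Omega(N)-\omega(N)\ge0$ is $O(v\log L)$, so this difference is at most $L^{1/3}$ with probability $1-o(1)$. The mean of $\log N^\flat$ is $O(T^{-2}\log X)$, since higher prime powers and primes dividing $q$ contribute only $O(v\log2q)$. So (iv) fails with probability $O(1/T)$.

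Thus, outside an event of probability $o(1)$, $N$ is regular if $\omega(N)\le L+u\sqrt L$ and heavy otherwise. The first alternative has probability $\rho+o(1)$.
\end{proof}

\subsection{Counting functions}
A \emph{cluster} is a triple $c=(N,x,t)$. Its levels are $x+tg(\arg z)$, with $z\in\Lambda$ and $|z|^2=N$. We call $x$ its centre and $x\pm t$ its edges, and we call $c$ regular or heavy if $N$ is. Put
\[
f_c(\xi)=\frac1\nu\#\{z\in\Lambda:|z|^2=N,\ x+tg(\arg z)\in\xi+B\},\qquad\chi_c=\min(f_c,1).
\]
A regular $N$ is not a square, so its equivalence classes have exactly $\nu$ points. For regular $c$, therefore, $f_c$ is integer valued and $\chi_c$ is an indicator function. Replacing the angles by uniformly distributed ones gives, for $t\ne0$,
\begin{equation}\label{fbar}
\bar f_c(\xi)=r(N)\,\kappa_t(\xi-x),\qquad\kappa_t(\xi)=\int_{(\xi+B)\cap(-|t|,|t|)}\frac{ds}{\pi\sqrt{t^2-s^2}} .
\end{equation}
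Both $f_c$ and $\bar f_c$ have integral $|B|r(N)$.

The levels \eqref{levels} are divided into the clusters $(N,(N+\beta)/\Delta,\eta N/\Delta)$. Let $\Cc$ be the set of regular ones. They satisfy
\begin{equation}\label{mass}
\tau/L\le|t|\le2\tau,\qquad r(N)\ll2^K,\qquad\sum_{c\in\Cc}r(N)\ll DX\cdot\#\Oc\ll Y .
\end{equation}

\begin{lem}\label{lem:discard}
The set of $\xi$ for which $\xi+B$ contains a level from a cluster outside $\Cc$ has measure $o(Y)$.
\end{lem}

\begin{proof}
Each cluster affects an interval of length $O(1+\tau)$. By \eqref{few} and \eqref{offsets}, the heavy clusters affect a set of measure $O(2^{-L^{1/3}}Y/D)=o(Y)$. The remaining ones have $\sum\int f_c=o(Y)$ by Lemma~\ref{lem:EK}.
\end{proof}

If $\rho=0$, the regular clusters also affect only a set of measure $o(Y)$, and the hole probability tends to $1$. In \S\S\ref{sec:indep}--\ref{sec:density} we assume that $\rho>0$.

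\section{Sums of random angles}\label{sec:sampler}

Give $\TT=\R/2\pi\Z$ its Haar probability measure. For a measurable $F:\TT\to[0,1]$ and $\theta\in\TT^\ell$, put
\[
S_F(\theta)=2^{-\ell}\sum_{\epsilon\in\{\pm1\}^\ell}F(\epsilon\cdot\theta)-\int_\TT F .
\]

\begin{lem}\label{lem:sampler}
For all integers $j,\ell\ge1$,
\[
\int_{\TT^\ell}S_F^{2j}\le2^{4j^2}j^{-\ell/2}.
\]
\end{lem}

\begin{proof}
Let $F_0=F-\int F$, so that $|F_0|\le1$. The moment is the average of
\begin{equation}\label{rows}
\int_{\TT^\ell}\prod_{i=1}^{2j}F_0(\epsilon^{(i)}\cdot\theta)\,d\theta
\end{equation}
over all $2j\times\ell$ matrices of signs with rows $\epsilon^{(1)},\dots,\epsilon^{(2j)}$.

Suppose that some row is not in the span of the others. Then there is a vector $\mathbf m\in\Z^\ell$ orthogonal to all rows except that one. Replacing $\theta$ by $\theta+t\mathbf m$ and averaging over $t\in\TT$ shows that \eqref{rows} vanishes.

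Otherwise each row occurs in a linear relation among the rows, and a generic combination of these relations has no zero coefficient. So the column space $V\subset\R^{2j}$ is orthogonal to a vector with no zero coordinate. By the Littlewood--Offord inequality of Erd\H os \cite{Erdos}, at most $\binom{2j}j\le4^jj^{-1/2}$ of the $4^j$ sign vectors are orthogonal to such a vector. For a given $V$ of this kind, the proportion of matrices with all columns in $V$ is therefore at most $j^{-\ell/2}$. Finally, at most $(4^j)^{2j}$ subspaces are spanned by sign vectors.
\end{proof}

We apply this with our value of $\ell$, which lies between $\frac13L(\log L)^{-2/3}$ and $L$, and with $j=\lfloor L^{1/10}\rfloor$. Put $\varepsilon_0=e^{-\ell/j}$. For large $X$ we have $1/\log X\le\varepsilon_0\le\exp(-L^{5/6})$, and Markov's inequality gives
\begin{equation}\label{deviation}
\meas\{\theta:|S_F(\theta)|>\varepsilon_0\}\le e^{2\ell}2^{4j^2}j^{-\ell/2}\le(\log X)^{-c(\log L)^{1/3}},
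\end{equation}
with an absolute constant $c>0$.

\section{Independence of distinct circles}\label{sec:indep}

We call a tuple $(N_0,\dots,N_k)$ of regular integers \emph{independent} if
\begin{equation}\label{indep}
\Big|\int_I(f_{c_0}-\bar f_{c_0})\,\chi_{c_1}\cdots\chi_{c_k}\,d\xi\Big|\le r(N_0)\exp(-L^{4/5})
\end{equation}
for every interval $I$ and all clusters $c_i=(N_i,x_i,t_i)$ with $x_i\in\R$ and $0<|t_i|\le\log X$.

\begin{prop}\label{prop:indep}
Let $X$ be large, let $0\le k\le T/2$, and let $h_1,\dots,h_k$ be nonzero integers. There are at most $X(\log X)^{-T}$ integers $N$ for which $(N,N+h_1,\dots,N+h_k)$ consists of regular integers and is not independent.
\end{prop}

\begin{proof}
Write $N_i=N+h_i$. We may assume that $|h_i|\le2X$. By translation we may take $x_0=0$ in \eqref{indep}. We may then suppose that $I\subset[-2\log X,2\log X]$, and that $|x_i|\le4\log X$, since otherwise the integrand vanishes. Put
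\[
F(\theta)=\frac1{|B|}\int_I1_B(t_0g(\theta)-\xi)\,\chi_{c_1}(\xi)\cdots\chi_{c_k}(\xi)\,d\xi .
\]
This function takes values in $[0,1]$ and has Lipschitz constant $O(\log X)$. The integral in \eqref{indep} equals
\begin{equation}\label{asF}
\frac{|B|}\nu\sum_{z\in\Lambda,\ |z|^2=N}\Big(F(\arg z)-\int_\TT F\Big).
\end{equation}

\emph{Step 1: there are few test functions.}
Fix $\mathbf s=(s_1,\dots,s_k)$. Consider all functions $F(\phi+\cdot)$, $\phi\in\TT$, which arise from regular $N_1,\dots,N_k$ with $N_i^\flat=s_i$. A Gaussian integer of norm $N_i$ factors uniquely as $z'z''$, with $|z'|^2=s_i$, $|z''|^2=N_i/s_i$ and $0\le\arg z''<\pi/2$. As $N_i/s_i$ has at most $2T^2$ prime factors, there are at most $4^{T^2}$ such $z''$. Given $s_i$, the arguments of the points of $\Lambda$ of norm $N_i$ are determined by the arguments of the $z''$ and their residues modulo $q$.

Record these residues, and record to within $(\log X)^{-4}$ the arguments of the $z''$, the numbers $\phi,x_i,t_i$, and the endpoints of $I$. There are $(\log X)^{O(T4^{T^2})}$ possible records. Each cluster has at most $\log X$ levels, and the record fixes each level to within $O((\log X)^{-3})$. So two functions with the same record differ uniformly by $O(T(\log X)^{-2})\le\varepsilon_0$. Choose one function for each record that occurs. Since $T4^{T^2}=(\log L)^{o(1)}$, this gives a family $\Fc(\mathbf s)$ with
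\begin{equation}\label{family}
\#\Fc(\mathbf s)\le(\log X)^{(\log L)^{1/4}}
\end{equation}
which approximates every $F(\phi+\cdot)$ to within $\varepsilon_0$.

\emph{Step 2: bad sets of primes are rare.}
Call a set of $\ell$ primes $p_1,\dots,p_\ell\in\Pc_q$ \emph{bad for $\mathbf s$} if $|S_G(\theta_{p_1},\dots,\theta_{p_\ell})|>2\varepsilon_0$ for some $G\in\Fc(\mathbf s)$. Divide $\TT$ into equal arcs $J$ of length $\asymp(\log X)^{-4}$. By \eqref{sector}, the sum of $1/p$ over $p\in\Pc_q$ with $\theta_p\in J$ is $O(|J|L)$. On a product of $\ell$ arcs, $S_G$ varies by $O(\ell(\log X)^{-3})\le\varepsilon_0$. So a product of arcs which contains the angles of a bad set lies in one of the sets in \eqref{deviation}, with $F=G\in\Fc(\mathbf s)$. Using \eqref{family} and $(CL)^\ell/\ell!\le(\log X)^C$, we obtain
\begin{equation}\label{badsum}
\begin{split}
\sum_{\text{bad for }\mathbf s}\frac1{p_1\cdots p_\ell}&\le\frac{(CL)^\ell}{\ell!}\,\#\Fc(\mathbf s)\,(\log X)^{-c(\log L)^{1/3}}\\
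&\le(\log X)^{-\frac c2(\log L)^{1/3}} .
\end{split}
\end{equation}

\emph{Step 3: failure of independence forces a bad set.}
Let $p_1,\dots,p_\ell\in\Pc_q$ be distinct primes dividing $N$ exactly once, and let $P$ be their product. Each $z$ of norm $N$ is uniquely of the form $w\varpi_1'\cdots\varpi_\ell'$, where $\varpi_i'$ is $\varpi_{p_i}$ or its conjugate, and $|w|^2=N/P$. Since $z\equiv w\bmod q$, we have $z\in\Lambda$ if and only if $w\in\Lambda$. Therefore \eqref{asF} is $|B|r(N)$ times the average, over these $w\in\Lambda$, of
\[
S_{F(\arg w+\cdot)}(\theta_{p_1},\dots,\theta_{p_\ell}).
\]
If the primes are not bad for $\mathbf s=(N_1^\flat,\dots,N_k^\flat)$, then each of these numbers is at most $4\varepsilon_0$ in absolute value, and \eqref{indep} holds.

\emph{Step 4: counting.}
The number of $N\le2X$ divisible by a prime of $\Pc$ which divides $h_1\cdots h_k$ is $O(TX\log X/y)$, which is negligible. For every other $N$, the product $P$ is coprime to each $s_i$. The conditions $P\mid N$ and $s_i\mid N+h_i$ then confine $N$ to one residue class modulo $P\lcm(\mathbf s)$. By (iv), this modulus is at most $X^{1/L+k/T}\le X$. So there are at most $3X/(P\lcm(\mathbf s))$ such $N$. With $d_k$ denoting the $k$-fold divisor function,
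\[
\sum_{\mathbf s}\frac1{\lcm(\mathbf s)}\le\sum_{n\le X}\frac{d_2(n)^k}n\le\sum_{n\le X}\frac{d_{2^k}(n)}n\le(1+\log X)^{2^T}.
\]
As $2^T=(\log L)^{o(1)}$, the proposition follows from \eqref{badsum}.
\end{proof}

\section{Close levels within a cluster}\label{sec:close}

We next show that a regular cluster rarely puts two levels in the same window. The argument is a variant of that of Erd\H os and Hall for close divisors \cite{EH2}.

\begin{prop}\label{prop:close}
We have $\displaystyle\sum_{c\in\Cc}\int(f_c-\chi_c)\,d\xi=o(Y)$.
\end{prop}

\begin{proof}
Consider the points $z$ of regular norm for which there is an inequivalent $z'$ of the same norm with $g(\theta)-g(\theta')=O(L/\tau)$, where $\theta,\theta'$ are their arguments. By \eqref{offsets} and \eqref{mass}, it suffices to show that there are $o(DX)$ such $z$. We discard the $O(X/L)$ points with $|\sin2(\theta-\theta_0)|<1/L$. Now
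\[
g(\theta)-g(\theta')=-2\sin(\theta-\theta')\sin(\theta+\theta'-2\theta_0).
\]
The two angles add up to $2(\theta-\theta_0)$. So one sine is at least $1/(2L)$ in absolute value, and the other is $O(L^2/\tau)$.

Let $w_2=\gcd(z,z')$. Then $z=w_1w_2$ and $z'=\zeta\bar w_1w_2$ for a unit $\zeta$, and the two angles are $2\arg w_1-\arg\zeta$ and $2\arg w_2+\arg\zeta-2\theta_0$. The first sine is nonzero because $z'\ne\pm z$. The second is nonzero because $z'\ne\pm\bar z$ in case (R), and because $\tan\theta_0$ is irrational in case (T). Hence $z$ has a divisor $w$ with
\begin{equation}\label{thin}
0<|\arg w-\phi|\le\varepsilon:=CL^2/\tau ,
\end{equation}
where $\phi$ is one of the finitely many directions in $\{0,\theta_0\}+\frac\pi4\Z$. Fix $\phi$.

Suppose first that all prime factors of $w$ have norm at most $y$. Then $|w|^2\le y^K\le\exp(2L^4)$. List the primitive vectors of $\Z[i]$ in the sector \eqref{thin} by increasing length, as $e_1,e_2,\dots$. The angle between any two of the first $j$ is at least $|e_j|^{-2}$, so $|e_j|^2\ge(j-1)/(2\varepsilon)$. Since $z$ is a multiple of some $e_j$ with $|e_j|^2\le\exp(2L^4)$, the number of such $z$ is
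\[
\ll X\big(|e_1|^{-2}+\varepsilon L^4\big).
\]
In case (R) we have $|e_1|\gg1/\varepsilon$. In case (T) we have $|e_1|\to\infty$, and $D$ is fixed. In both cases the bound is $o(DX)$.

Otherwise $w$ has a prime factor $\varpi$ of norm greater than $y$. Write $z=\varpi z_1$. As $z_1$ has $O(2^K)$ divisors, for given $z_1$ the condition \eqref{thin} confines $\arg\varpi$ to $O(2^K)$ arcs of length $2\varepsilon$. By \eqref{sector}, the number of such $z$ is
\[
\ll2^K\varepsilon\sum_{0<|z_1|^2\le2X/y}\frac X{|z_1|^2\log(2X/|z_1|^2)}\ll2^K\varepsilon LX\ll L^32^{-L^{1/3}}X ,
\]
which is again $o(DX)$.
\end{proof}

\section{Superposition of the clusters}\label{sec:super}

Let $\overline W=\sum_{c\in\Cc}\bar f_c$.

\begin{prop}\label{prop:super}
For every interval $U\subset[0,Y]$, the set of $\xi\in U$ for which $\xi+B$ contains none of the levels \eqref{levels} has measure
\[
\int_Ue^{-\overline W(\xi)}\,d\xi+o(Y).
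\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:discard}, we need to measure the set where $W=\sum_{c\in\Cc}\chi_c$ vanishes. Put $M=\exp(L^{3/4})$, and divide $[0,Y]$ into equal intervals $I$ of length $\asymp\tau/M^2$. This length tends to infinity. Write $\ave\cdot$ for the average over $I$. Let $\Cc_I$ be the set of $c\in\Cc$ with centre within $3\tau$ of $I$; the other clusters have $f_c=\bar f_c=0$ on $I$.

We claim that all but a proportion $o(1)$ of the intervals have the following properties:
\begin{enumerate}[(a)]
\item $\#\Cc_I\le M$, and no edge of a cluster in $\Cc$ lies within $\tau/M$ of $I$;
\item $\sum_c\langle\bar f_c^{\,3/2}\rangle=o(1)$ and $\sum_c\ave{f_c-\chi_c}=o(1)$;
\item the circles of any $k+1\le T/2$ distinct clusters in $\Cc_I$ form an independent tuple.
\end{enumerate}
By \eqref{few} and (ii), we have $\#\Cc\ll2^{-L+L^{2/3}}Y/D=o(MY/\tau)$, which gives (a). By \eqref{fbar} and \eqref{mass},
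\[
\sum_{c\in\Cc}\int\bar f_c^{\,3/2}\ll\sum_{c\in\Cc}\frac{r(N)^{3/2}}{|t|^{1/2}}\ll Y\Big(\frac{2^KL}\tau\Big)^{1/2}=o(Y).
\]
Together with Proposition~\ref{prop:close}, this gives (b).

For (c), take $\xi\in[0,Y]$ and write $\Delta\xi=n+\xi'$ with $n\in\Z$ and $0\le\xi'<1$. A cluster with centre within $4\tau$ of $\xi$ has $N=n+h$ and offset $\beta$, where $(h,\beta)$ belongs to
\[
\mathcal H(\xi')=\{(h,\beta)\in\Z\times\Oc:|h+\beta-\xi'|\le4\tau\Delta\}.
\]
This set does not depend on $n$, and by \eqref{offsets} its elements have distinct $h$. Its mean size over $\xi'$ is $8\tau\Delta\,\#\Oc=o(\log X)$. Thus $\#\mathcal H(\xi')\le\log X$ for $\xi'$ outside a set of measure $o(1)$. For each such $\xi'$, apply Proposition~\ref{prop:indep} to all tuples of at most $T/2$ distinct elements of $\mathcal H(\xi')$. This excludes at most $T(\log X)^{-T/2}X=o(X)$ values of $n$. So the excluded $\xi$ have measure $o(Y)$, and an interval containing a point which is not excluded satisfies (c). This proves the claim.

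On an interval with (a), each $\bar f_c$ is constant up to a factor $1+O(1/M)$, by \eqref{fbar}. The same then holds for $\overline W$, and (b) gives $\max_c\sup_I\bar f_c=o(1)$. By \eqref{mass}, the proportion of intervals with $\langle\overline W\rangle>C$ is $O(1/C)$. It therefore suffices to show that, along any sequence of intervals satisfying (a)--(c) with $\langle\overline W\rangle\to m<\infty$, the distribution of $W$ on $I$ tends to the Poisson law of mean $m$.

Write $(w)_k=w(w-1)\cdots(w-k+1)$, and put
\[
\mu_k=\ave{(W)_k},\qquad\mu_{k+1}'=\sum_{c}\ave{f_c\,(W-\chi_c)_k}=\sum_{\substack{c_0,\dots,c_k\in\Cc_I\\ \text{distinct}}}\ave{f_{c_0}\chi_{c_1}\cdots\chi_{c_k}}.
\]
The same formulas with $\chi$ in place of $f$ give $\mu_{k+1}$. Fix $k$. By (a), (c) and \eqref{indep}, replacing $f_{c_0}$ by $\bar f_{c_0}$ changes the last sum by $O(M^{k+3}\exp(-L^{4/5}))=o(1)$. The sum of $\bar f_{c_0}$ over $c_0\notin\{c_1,\dots,c_k\}$ is $m+o(1)$, uniformly on $I$. Hence
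\[
\mu_{k+1}\le\mu_{k+1}'=(m+o(1))\mu_k+o(1).
\]
In particular all $\mu_k$ and $\mu_k'$ stay bounded. For $R>k$ and integers $w\ge0$ we have $(w)_k\le R^k+(w)_{k+1}/(R-k)$. Therefore
\[
\mu_{k+1}'-\mu_{k+1}\le R^k\sum_c\ave{f_c-\chi_c}+\frac{\mu_{k+2}'}{R-k}.
\]
By (b), and as $R$ is arbitrary, the left side tends to zero. By induction $\mu_k\to m^k$. These are the factorial moments of the Poisson law, which is determined by its moments.
\end{proof}

\section{The density of the clusters}\label{sec:density}

\begin{prop}\label{prop:density}
In the planar case, $\displaystyle\int_0^Y\big|\overline W(\xi)-\rho|B|\big|\,d\xi=o(Y)$.
\end{prop}

This requires the mean of $r^*(N)$ in almost all intervals of length $(\log X)^{\log2+o(1)}$; compare \cite{Sun} for divisor functions. We use the classical relation between shifted convolutions and the hyperbolic circle problem \cite[Chapter~12]{Iwaniec}.

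\begin{lem}\label{lem:shift}
There are numbers $\mathfrak S(h)\ge0$, with
\begin{equation}\label{meanS}
\sum_{1\le h\le x}\mathfrak S(h)=\frac{\pi^2}{4v^2}\,x+O(q\log^22x)\qquad(x\ge1),
\end{equation}
such that uniformly for $1\le h\le\log X$,
\[
\sum_Nr^*(N)r^*(N+h)\le(\rho^2+o(1))\,\frac{8X}{\nu^2}\,\mathfrak S(h).
\]
\end{lem}

\begin{proof}
To $z=x_1+ix_2$ and $z'=x_1'+ix_2'$ we attach the matrix
\[
A=\begin{pmatrix}x_1+x_1'&x_2'-x_2\\x_2+x_2'&x_1-x_1'\end{pmatrix}.
\]
It has $\det A=|z|^2-|z'|^2$, and the sum of the squares of its entries is $\|A\|^2=2|z|^2+2|z'|^2$. This identifies $\Lambda^2$ with a lattice $\mathcal M$ of index $4v^2$ in $M_2(\Z)$, which contains $4qM_2(\Z)$. The pairs to be counted have $\det A=h$ and $\|A\|^2\le8X$. Each integer matrix of determinant $h$ is uniquely $\gamma A_0$, with $\gamma\in\SL_2(\Z)$ and
\[
A_0=\begin{pmatrix}a&b\\0&d\end{pmatrix},\qquad ad=h,\quad0\le b<d .
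\]

We claim that for each $A_0$, each $k\ge3$ and each $\gamma_1\in\SL_2(\Z)$,
\begin{equation}\label{hyp}
\#\{\gamma\equiv\gamma_1\bmod k:\|\gamma A_0\|^2\le8X\}=\frac{48X}{h\,\#\SL_2(\Z/k)}+O(X^{11/12}).
\end{equation}
Since $\|A\|^2=2h\cosh\dist(i,Ai)$, we are counting the points of the orbit $\Gamma(k)A_0i$ in a hyperbolic disc about $\gamma_1^{-1}i$ of radius $R$, where $2h\cosh R=8X$. The disc has area $8\pi X/h-2\pi$, and the surface $\Gamma(k)\backslash\mathbb H$ has area $\frac\pi6\#\SL_2(\Z/k)$. The injectivity radius at $A_0i$ is $\gg1/h$, because $\|A_0^{-1}\gamma A_0\|^2$ lies in $h^{-2}\Z$ and exceeds $2$ for $1\ne\gamma\in\Gamma(k)$. At $\gamma_1^{-1}i$ it is likewise $\gg1$.

Let $\varphi,\varphi'$ be the uniform probability densities on the discs of radius $\varepsilon=X^{-1/12}$ about these two points of the surface. Their $L^2$ norms are $O(1/\varepsilon)$. Let $\mathcal K_R$ be convolution with the indicator function of a disc of radius $R$. Our count lies between the two inner products $(\mathcal K_{R\pm2\varepsilon}\varphi,\varphi')$. By Selberg's theorem \cite{Selberg}, the spectrum of the Laplacian on functions of mean zero lies in $[3/16,\infty)$, so $\mathcal K_R$ has norm $O(e^{3R/4})$ on that space. The error in \eqref{hyp} is thus $O(\varepsilon X+\varepsilon^{-2}X^{3/4})$, as claimed.

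Let $\psi(A)$ be the proportion of $\gamma\in\SL_2(\Z/4q)$ with $\gamma A\in\mathcal M$, and define
\[
\mathfrak S(h)=\frac6h\sum_{A_0}\psi(A_0).
\]
If $\mathfrak S(h)=0$ there are no pairs to count. Otherwise $\mathfrak S(h)\gg1/(hq^3)$. Let $P$ be a product of boundedly many distinct primes of $\Pc$, so that $P=X^{o(1)}$ and $(P,2qh)=1$. Apply \eqref{hyp} with $k=4qP$. We find that $(8+o(1))X\mathfrak S(h)$ matrices $A\in\mathcal M$ have $\det A=h$ and $\|A\|^2\le8X$. They are equidistributed, with a power saving, among the matrices of determinant $h$ modulo $P$.

For $p\in\Pc$ there are $p^3-p$ matrices of determinant $h$ modulo $p$. Each of the conditions $p\mid|z|^2$ and $p\mid|z'|^2$ holds for $(2p-1)(p-1)$ of them, and the two conditions exclude each other. In the model where different $p$ are independent, $\omega(|z|^2)$ and $\omega(|z'|^2)$ therefore have mean and variance $L+O(\log L)$, and covariance $O(1)$. Comparing moments as in Lemma~\ref{lem:EK}, we see that they are asymptotically independent and normal, uniformly in $h$. Both are at most $K$ for a proportion $\rho^2+o(1)$ of the pairs. This gives the upper bound.

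It remains to prove \eqref{meanS}. Let $\psi_a$ be the mean of $\psi$ over the matrices with first column $(a,0)^t$. Since $\psi$ is periodic modulo $4q$,
\[
\sum_{h\le x}h\,\mathfrak S(h)=6\sum_{a\le x}\Big(\frac{x^2}{2a^2}\psi_a+O\Big(\frac{qx}a\Big)\Big)=3x^2\sum_{a\ge1}\frac{\psi_a}{a^2}+O(qx\log2x).
\]
The columns whose entries have greatest common divisor $a$ form the $\SL_2(\Z)$-orbit of $(a,0)^t$, and have density $6/(\pi a)^2$. As $\psi$ is left invariant under $\SL_2(\Z)$, the sum $\sum_a6\psi_a/(\pi a)^2$ is the mean of $\psi$ over all matrices. This mean is $1/(4v^2)$, the density of $\mathcal M$. Partial summation gives \eqref{meanS}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:density}]
Put
\begin{equation}\label{H}
H=\lfloor2^{-L^{1/3}/2}\tau\rfloor ,
\end{equation}
and $V(x)=H^{-1}\sum_{x<N\le x+H}r^*(N)$. Then $V$ is supported in $[0,2X]$, and $\int V=(\rho+o(1))2DX$ by Lemma~\ref{lem:EK}. Also
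\[
\int V^2=\frac1{H^2}\sum_{|h|<H}(H-|h|)\sum_Nr^*(N)r^*(N+h).
\]
The term $h=0$ is $O(2^KDX/H)=o(D^2X)$. By Lemma~\ref{lem:shift}, the other terms give at most $(\rho^2+o(1))2D^2X$. Expanding the square, we find $\int_0^{2X}(V-\rho D)^2=o(D^2X)$. Hence
\begin{equation}\label{short}
\int_0^{2X}|V(x)-\rho D|\,dx=o(DX)=o(Y).
\end{equation}

Write $k_x(\xi)=\kappa_{\eta Dx}(\xi-Dx)$, so that $\overline W=\sum_Nr^*(N)k_N$ and $\|k_x\|_1=|B|$. For regular $N$ we have $H=o(|\eta|N)$. Translation and dilation are continuous in $L^1$, so $\|k_N-k_x\|_1=o(1)$ when $|x-N|\le H$. With errors $o(Y)$ in $L^1$, we may therefore replace $\overline W$ first by $\int V(x)k_x\,dx$ and then, using \eqref{short}, by $\rho D\int_0^{2X}k_x\,dx$. For $C\le\xi\le Y$, with $C$ depending on $B$, the last function equals
\[
\rho D\int_\TT\int_0^{2X}1_B\big(Dx(1+\eta g(\theta))-\xi\big)\,dx\,d\theta=\rho|B|+o(1).\qedhere
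\]
\end{proof}

\section{Level spacings: Proof of Theorems~\ref{thm:main} and~\ref{thm:transition}}\label{sec:spacings}

Propositions~\ref{prop:super} and~\ref{prop:density}, together with the remark after Lemma~\ref{lem:discard} when $\rho=0$, show that in the planar case the levels $DQ(z)$ satisfy
\begin{equation}\label{planar}
\hole(Y;B)\longrightarrow e^{-\rho|B|}.
\end{equation}
The hole probability changes by $o(1)$ if we add or delete $o(Y)$ levels, move every level by $o(1)$, or translate all levels by a bounded amount.

\begin{proof}[Proof of Theorem~\ref{thm:transition}]
Passing to subsequences, we may assume that $\Phi(u)$ converges. Write $\alpha=(a/b)e^\delta$. We use case (R), with
\[
\Lambda=a\Z+ib\Z,\qquad q=v=ab,\qquad\eta=\tanh\delta,\qquad X=Y/D\ge Y .
\]
For $z=am+ibn$,
\[
\frac\pi4\big(\alpha m^2+\alpha^{-1}n^2\big)=\cosh\delta\cdot DQ(z).
\]
Since $\delta\ll(\log Y)/Y$, the factor $\cosh\delta$ moves the relevant levels by $o(1)$. We have $\tau\asymp Y|\alpha-a/b|$ and $L=\log\log Y+o(1)$. So the assumptions of \S\ref{sec:clusters} hold with the same limit $\rho$, and \eqref{planar} gives the hole probability for $\sigma=0$. The Dirichlet spectrum differs by $O(\sqrt Y)$ levels.

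For $0<\sigma<\infty$ the variables still separate. The Robin frequencies $k_m$ of an interval of length $l$ satisfy $lk_m=\pi m+2\arctan(\sigma/k_m)$, $m\ge0$. Hence
\[
k_m^2=(\pi m/l)^2+4\sigma/l+O(m^{-2})\qquad(m\ge1).
\]
Apart from $o(Y)$ levels, the Robin spectrum is thus a translate of the Neumann spectrum up to errors $o(1)$, as in \cite{RW2}. So it has the same limiting hole probability.

Finally, by Weyl's law the gaps below $Y$ are $o(Y)$, and so
\[
\hole\big(Y;(0,s)\big)=\frac1Y\sum_{\lambda_n\le Y}\max(\lambda_{n+1}-\lambda_n-s,\,0)+o(1).
\]
The sums on the right are convex in $s>0$, and converge to the differentiable function $e^{-\rho s}$. Their right derivatives therefore converge to $-\rho e^{-\rho s}$, which is \eqref{tail}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:all}]
If $Y\ge1/\delta_j$ and $j$ is large, then $a_jb_j\le b_j^{7/3}\le(\log\log\log Y)^{1/3}$ by \eqref{liouville}. For $Y=Y_j$ we have $u\asymp(\log\log Y_j)^{1/10}$, so Theorem~\ref{thm:transition} applies with $\rho\to1$. For $Y=1/\delta_j$ it applies with $\rho\to0$. Intermediate values of $Y$ give any prescribed $u\in\R$.
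\end{proof}

We now justify the consequences stated before Theorem~\ref{thm:main}. Suppose that $\hole(Y_j;B)\to e^{-|B|}$ for all $B$. By Weyl's law, the mean number of points of $\{\lambda_n-\xi\}$ in an interval tends to its length. By Kallenberg's criterion \cite[Proposition~16.17]{Kallenberg}, these two facts imply convergence in distribution to the Poisson process. The number of points in $[0,1]$ converges in distribution and its mean tends to the mean of the limit, so it is uniformly integrable. Hence the expected number of points in $[0,1]$ whose next $k$ gaps lie in given bounded intervals tends to its Poisson value. This gives the joint limit law of $k$ consecutive gaps, and with it \eqref{joint}.

\section{Tori and boxes: Proof of Theorem~\ref{thm:generic}}

Let $B_1,B_2,\dots$ list the finite unions of intervals with rational endpoints. Let $G_j$ be the set of tori, or of boxes, for which there is $Y>j$ with
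\[
|\hole(Y;B_i)-e^{-|B_i|}|<1/j\qquad\text{for all }i\le j .
\]
The levels vary continuously, so $G_j$ is open. Since $\hole$ is monotone in $B$, every member of $\bigcap_jG_j$ is Poissonian along a sequence. By Baire's theorem it suffices to show that each $G_j$ is dense. We take $u=L^{1/10}$, so that $\rho=1$.

\subsection{Tori}
The normalized spectrum consists of the numbers $\frac\pi2|w|^2$, where $w$ runs over a unimodular lattice modulo $\pm1$. The lattices $v^{-1/2}\Lambda$, with $\Lambda\subset\Z[i]$, are dense among unimodular lattices. Fix one, and fix $\theta_0$ as in case (T). Stretch the lattice by $e^{\delta/2}$ in the direction $\theta_0$ and by $e^{-\delta/2}$ in the orthogonal direction, where $\tanh\delta=\eta$. The new spectrum is $\cosh\delta\cdot DQ(z)$. By \eqref{planar}, the new torus lies in $G_j$ for large $X$, and it tends to the original one.

\subsection{Boxes}
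The eigenvalues are $\alpha_1m_1^2+\dots+\alpha_dm_d^2$, and a common scaling of the $\alpha_i$ has no effect after unfolding. So it suffices to approximate boxes with $(\alpha_1,\alpha_2)=(a^2,b^2)$, for fixed integers $a,b$. Replace these two coefficients by $(1+\eta)a^2$ and $(1-\eta)b^2$. Choose $(\alpha_3,\dots,\alpha_d)$ at random, with a fixed smooth density supported near the given value. Limits below are in probability.

The eigenvalues are $Q(z)+\beta(\mathbf m)$, where $z\in\Lambda=a\Z+ib\Z$ and $\beta(\mathbf m)=\sum_{i\ge3}\alpha_im_i^2$. Take $\Delta=X^{1-d/2}$. Deleting $o(1/\Delta)$ offsets changes the measure of the set of holes, and changes $\overline W$ in $L^1$, by $o(Y)$. We may thus restrict to the $O(1/\Delta)$ vectors $\mathbf m$ with $X^{2/5}\le m_i\le C\sqrt X$. For $\mathbf m\ne\mathbf m'$ put
\[
R=\max_i|m_i^2-m_i'^2|\ge X^{2/5}.
\]
The random variable $\beta(\mathbf m)-\beta(\mathbf m')$ has a density $\psi$ supported in an interval of length $O(R)$, with $\psi\ll R^{-1}$ and $\psi'\ll R^{-2}$. So the expected number of pairs closer than $\Delta\log X$ is $o(1/\Delta)$. After deleting them, \eqref{offsets} holds and Proposition~\ref{prop:super} applies.

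It remains to compute $\overline W$, and for this we may restore the deleted pairs. For a fixed interval $J\subset(0,2]$, let
\[
\mu=\sum_{N\in XJ}r^*(N)\delta_N-D\,1_{XJ}(x)\,dx .
\]
By Lemma~\ref{lem:EK}, the distribution function of $\mu$ is $o(X)$. By the bound $O(X^{1/3})$ for the remainder in the circle problem, $|\mu|$ gives mass $O(R)$ to intervals of length $R\ge X^{2/5}$. With $H$ as in \eqref{H}, put
\[
V_J(x)=\frac1H\sum_{\mathbf m}\mu\big((x-\beta(\mathbf m),\,x-\beta(\mathbf m)+H\Delta]\big).
\]
If $k$ is the triangular probability density on $[-H\Delta,H\Delta]$, then
\[
\int V_J^2=\Delta^2\sum_{\mathbf m,\mathbf m'}\iint k\big(x-x'+\beta(\mathbf m)-\beta(\mathbf m')\big)\,d\mu(x)\,d\mu(x').
\]
Since $H\Delta<1$, the terms $\mathbf m=\mathbf m'$ contribute $O(2^KX/H+\Delta X)=o(X)$. In the other terms, taking expectations replaces $k$ by a function with the same bounds as $\psi$. Its convolution with $\mu$ is $O(1)$, and by partial integration it is also $o(X)/R$. The proportion of pairs with $R\le\varepsilon X$ is small with $\varepsilon$. Hence $\int V_J^2$ has expectation $o(X)$. As $V_J$ is supported in an interval of length $O(X)$, we get $\int|V_J|=o(X)$.

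Let $U_J(\xi)$ be $H^{-1}$ times the sum of $r^*(N)$ over the clusters with $N\in XJ$ and centre in $(\xi,\xi+H]$. Then $U_J(\xi)=V_J(\Delta\xi)+w_J(\xi/Y)+o(1)$, where
\[
w_J(x)=\lim_{X\to\infty}D\Delta\,\#\{\mathbf m:xX-\beta(\mathbf m)\in XJ\}
\]
is continuous. Divide $(0,2]$ into intervals $J$ of length $\varepsilon$. Those within $\sqrt\varepsilon$ of the origin contribute $O(\sqrt\varepsilon\,Y)$ to $\|\overline W\|_1$. For each of the others, the kernels $\kappa_{\eta N/\Delta}$ with $N\in XJ$, and their translates by at most $H$, agree with a single kernel $\kappa^J$ up to an $L^1$ error which is small with $\varepsilon$. So $\overline W$ differs from $\sum_J\kappa^J*U_J$ in $L^1$ by a small multiple of $Y$. Each $\kappa^J$ has integral $|B|$ and is supported within $O(\tau)$ of the origin. Letting $\varepsilon\to0$, we obtain
\[
\int_0^Y\big|\overline W(\xi)-|B|\,w(\xi/Y)\big|\,d\xi=o(Y),\qquad w=w_{(0,2]}.
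\]

For $0\le x\le1$, $w(x)$ is a constant multiple of $x^{d/2-1}$, and $w(\xi/Y)$ is the density of levels at $\xi$ given by Weyl's law. On an interval $[xY,(x+\varepsilon)Y]$ with $x>0$, unfolding multiplies lengths by $w(x)(1+O_x(\varepsilon))$. Apply Proposition~\ref{prop:super} there to the set $B/w(x)$, and let $\varepsilon\to0$. The hole probability of the unfolded spectrum tends to $e^{-|B|}$. So for large $X$ the random box lies in $G_j$ with positive probability, and $G_j$ is dense. \qed

\begin{thebibliography}{99}

\bibitem{ABR} C. Aistleitner, V. Blomer and M. Radziwi{\l}{\l}, \emph{Triple correlation and long gaps in the spectrum of flat tori}, arXiv:1809.07881.

\bibitem{BT} M. V. Berry and M. Tabor, \emph{Level clustering in the regular spectrum}, Proc. Roy. Soc. London A 356 (1977), 375--394.

\bibitem{CK} R. D. Connors and J. P. Keating, \emph{Two-point spectral correlations for the square billiard}, J. Phys. A 30 (1997), 1817--1830.

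\bibitem{Erdos} P. Erd\H os, \emph{On a lemma of Littlewood and Offord}, Bull. Amer. Math. Soc. 51 (1945), 898--902.

\bibitem{EH2} P. Erd\H os and R. R. Hall, \emph{The propinquity of divisors}, Bull. London Math. Soc. 11 (1979), 304--307.

\bibitem{EH} P. Erd\H os and R. R. Hall, \emph{On the angular distribution of Gaussian integers with fixed norm}, Discrete Math. 200 (1999), 87--94.

\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular $2$-tori}, Ann. of Math. 161 (2005), 679--725.

\bibitem{Iwaniec} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Amer. Math. Soc., 2002.

\bibitem{Kallenberg} O. Kallenberg, \emph{Foundations of modern probability}, 2nd ed., Springer, 2002.

\bibitem{KMW} W. Kim, J. Marklof and M. Welsh, \emph{Values of ternary quadratic forms at integers and the Berry--Tabor conjecture for $3$-tori}, arXiv:2601.03209.

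\bibitem{Kubilius} I. Kubilius, \emph{The distribution of Gaussian primes in sectors and contours}, Leningrad. Gos. Univ. U\v c. Zap. Ser. Mat. Nauk 137 (1950), 40--52.

\bibitem{KL} P. Kurlberg and S. Lester, \emph{Poisson spacing statistics for lattice points on circles}, arXiv:2112.08522.

\bibitem{Major} P. Major, \emph{Poisson law for the number of lattice points in a random strip with finite area}, Probab. Theory Related Fields 92 (1992), 423--464.

\bibitem{Makino} H. Makino, \emph{$E(k,L)$ level statistics of classically integrable quantum systems based on the Berry--Robnik approach}, arXiv:2208.09845.

\bibitem{Marklof} J. Marklof, \emph{Pair correlation densities of inhomogeneous quadratic forms}, Ann. of Math. 158 (2003), 419--471.

\bibitem{Mitsui} T. Mitsui, \emph{Generalized prime number theorem}, Jap. J. Math. 26 (1956), 1--42.

\bibitem{RSZ} Z. Rudnick, P. Sarnak and A. Zaharescu, \emph{The distribution of spacings between the fractional parts of $n^2\alpha$}, Invent. Math. 145 (2001), 37--57.

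\bibitem{RW} Z. Rudnick and I. Wigman, \emph{On the Robin spectrum for the hemisphere}, arXiv:2008.12964.

\bibitem{RW2} Z. Rudnick and I. Wigman, \emph{The Robin problem on rectangles}, arXiv:2103.15129.

\bibitem{RWY} Z. Rudnick, I. Wigman and N. Yesha, \emph{Differences between Robin and Neumann eigenvalues}, Comm. Math. Phys. 388 (2021), 1603--1635.

\bibitem{Sarnak} P. Sarnak, \emph{Values at integers of binary quadratic forms}, CMS Conf. Proc. 21 (1997), 181--203.

\bibitem{Selberg} A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. 8 (1965), 1--15.

\bibitem{Sinai} Ya. G. Sinai, \emph{Poisson distribution in a geometric problem}, Adv. Soviet Math. 3 (1991), 199--214.

\bibitem{Sun} Y.-C. Sun, \emph{On divisor bounded multiplicative functions in short intervals}, preprint, 2024.

\end{thebibliography}

\end{document}
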